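\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{thm-restate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\dd}{\mathfrak d}
\newcommand{\DD}{\mathfrak D}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Gal}{\operatorname{Gal}}

\title{Deep Ramification in Families\\ and the Wildness of Recursive Towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

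\begin{document}
\maketitle

\begin{abstract}
We study how wild ramification varies among the fibers of an infinite Galois cover of a $p$-adic curve, with no hypothesis on the Galois group. If the curve has genus $g$ and $s$ punctures, then either no fiber is deeply ramified, or all but at most $2g-2+s$ of them are. For $p$-adic Lie groups, rigidity of this kind follows from theorems of Sen and of Liu and Zhu. For arbitrary groups we deduce it from an inequality between differents that is uniform over all finite covers. As an application, every recursive tower over a number field with finite branch locus is deeply ramified at some prime, for every starting point with infinite orbit. So the Garcia--Stichtenoth construction has no tame analogue over number fields. The case of a single self-map proves the wild ramification conjecture of~\cite{BIJJLMRS} in dimension one.
\end{abstract}

\section{Introduction}

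Over a finite field, infinite towers with very little ramification can be written down by iterating one equation~\cite{GS}. Over a number field, the standard source of infinite extensions that are tamely and finitely ramified is the Golod--Shafarevich inequality, which gives no equations. Aitken, Hajir, and Maire~\cite{AHM} asked whether the first method could be transported to number fields, by specializing an infinite, finitely branched cover of a curve. Sing's dynamical analogue of Sen's theorem~\cite{Sing} rules this out for the iterates of a polynomial of prime-power degree.

Behind this lies a local question: how does the ramification in the fiber of an infinite cover depend on the base point? If the Galois group is a $p$-adic Lie group, Sen theory answers it. The groups arising in dynamics are usually far from analytic, and there the question has been approached through explicit equations. We answer it for all profinite groups, up to a bounded number of base points.

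An algebraic extension of a $p$-adic field is \textit{deeply ramified} if the differents of its finite subextensions have unbounded valuation. For a Galois extension this says that every upper ramification group is nontrivial. A deeply ramified extension is, in particular, infinitely wildly ramified. We write $\LL_x$ for the field cut out by the fiber of a cover $\LL$ over a point $x$ (see Section 1.3).

\begin{restatable*}{theorem}{TheoremMain}\label{TheoremMain}
Let $U$ be a smooth curve of genus $g$ with $s$ punctures over a $p$-adic field $K$, with $2g-2+s\geq 0$. Let $\LL$ be an unramified Galois cover of $U$ with arbitrary profinite Galois group. Then one of the following holds.
\begin{enumerate}[(i)]
\item $\LL_x$ is deeply ramified for every $x\in U(\bar K)$, with at most $2g-2+s$ exceptions.
\item No $\LL_x$ is deeply ramified, and every $x\in U(\bar K)$ lies in a disc over which $\LL$ splits.
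\end{enumerate}
\end{restatable*}

For example, if a cover of $\PP^1\setminus\{0,1,\infty\}$ has two tame fibers, then none of its fibers is deeply ramified. The theorem follows from a statement about finite covers, Theorem~\ref{TheoremInequality}: the differents of any $2g-1+s$ fibers bound the different of any other fiber linearly, with constants independent of the cover.

Our first application is to recursive towers. A curve $R\subset X\times X$ over a number field $F$ defines a recursion $(\alpha_n,\alpha_{n+1})\in R$. Let $F_n(\alpha)$ be the field generated by all points reached from $\alpha$ in at most $n$ steps. We call the recursion \textit{finitely branched} if the corresponding tower of function fields is geometrically infinite and has finitely many branch points (Definition~\ref{DefRecursion}). Post-critically finite maps, Hecke correspondences, and the tower $y^2=(x^2+1)/2x$ of Garcia and Stichtenoth are examples.

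\begin{restatable*}{theorem}{TheoremRecursive}\label{TheoremRecursive}
For every finitely branched recursion over a number field $F$ there are a prime $\pp$ of $F$ and a constant $\kappa>0$ with the following property. If $\alpha\in X(F)$ has infinitely many descendants, then
$$v_\pp\big(\DD_{F_n(\alpha)/F}\big)\geq \kappa n-O(1).$$
In particular $F_\infty(\alpha)/F$ is deeply ramified at $\pp$, and the root discriminants of the fields $F_n(\alpha)$ grow at least exponentially.
\end{restatable*}

Taking $R$ to be the transposed graph of a self-map proves Conjecture~6 of Bridy, Ingram, Jones, Juul, Levy, Manes, Rubinstein-Salzedo, and Silverman~\cite{BIJJLMRS} for curves. Our second application assumes no self-similarity. It covers, for instance, arbitrary compositions $\varphi_n=f_1\circ\cdots\circ f_n$ of maps of bounded degree whose critical values stay in a finite set.

\begin{restatable*}{theorem}{TheoremGenusZero}\label{TheoremGenusZero}
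Let $F$ be a number field and $B\subset\PP^1(\bar F)$ a finite Galois-stable set. Let $\varphi_1,\varphi_2,\ldots\in F(z)$ have unbounded degrees and critical values in $B$, and suppose that only finitely many primes divide the orders of their monodromy groups. Then there is a prime $\pp$ of $F$ such that $F\big(\bigcup_n\varphi_n^{-1}(\alpha)\big)$ is deeply ramified at $\pp$ for all but at most $\#B-2$ points $\alpha\in\PP^1(F)\setminus B$.
\end{restatable*}

\subsection{Prior work.}

Sen~\cite{Sen} showed that a $p$-adic Lie extension is deeply ramified as soon as its inertia group is infinite. Liu and Zhu~\cite{LiuZhu} showed that a $p$-adic local system which is de Rham at one point is de Rham everywhere, with constant weights. Combined with~\cite{SenLie}, this shows that for a Lie cover either all fibers are deeply ramified or none is. He~\cite{He} relates the perfectoidness of the stalks of a Lie cover to its geometric Sen operator. These arguments pass through a finite-dimensional Lie algebra, which a general cover does not have.

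For iterated extensions, wild ramification was studied in~\cite{AHM} through polynomial discriminants, and in~\cite{Sing} through Hasse--Herbrand functions. Feiner~\cite{Feiner} treated post-critically bounded polynomials with potentially good reduction. Hamblen and Jones~\cite{HJ} treated several families of rational maps by finding roots of unity in their preimage fields. Barcau and Pa\c{s}ol~\cite{BP} proved that an integral branch of a monic integral polynomial with inseparable reduction is either unramified or deeply ramified. Some of these results describe individual branches, which ours do not.

Our two main tools have precedents. Proposition~\ref{PropDouble} is a finite-level form of the non-splitting of the Faltings extension, as in Hyodo~\cite{Hyodo}. Playing an invariant differential against a Kummer cocycle is also the mechanism of~\cite{He}. Proposition~\ref{PropSubharmonic} is a variant of the Riemann--Hurwitz formulas for different and weight functions in~\cite{CTT,BN,Wae}. What we add is the observation that together they make each fiber of bounded different use up one unit of the Euler characteristic of $U$.

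\subsection{Outline of the paper.}

Section 2 studies the different of a finite cover along the components of a semistable model. Section 3 proves the uniform inequality and Theorem~\ref{TheoremMain}. Section 4 contains the applications to number fields, with examples and the questions that remain open.

\subsection{Notation.}
\begin{enumerate}[\indent--]
\item $K$ is a \textit{$p$-adic field}: a complete discretely valued field of characteristic $0$ with perfect residue field $k$ of characteristic $p$,
\item $\pi$ is a uniformizer of $K$, $v$ is the valuation with $v(\pi)=1$, and $e=v(p)$,
\item $\DD$ denotes the different, and for an algebraic extension $L/K$ we let $\dd(L)$ be the supremum of $v(\DD_{L'/K})$ over finite subextensions $L'$,
\item $X$ is a smooth projective geometrically connected curve of genus $g$, $B$ is a Galois-stable set of $s$ geometric points, and $U=X\setminus B$,
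\item $m=2g-1+s$, which we assume is positive,
\item a \textit{cover} of $U$ is a Galois extension $\LL$ of $K(X)$ unramified over $U$, which may be infinite and may extend the constants,
\item $\LL_x\subset\bar K$ is the residue field of $\LL$ at a place above $x\in U(\bar K)$,
\item $c,c_0,c_1,\ldots$ are constants that never depend on the cover.
\end{enumerate}

Thus $L$ is deeply ramified exactly when $\dd(L)=\infty$; see~\cite{CG} for equivalent conditions. If $K'/K$ is finite, then
\begin{equation}\label{eqBaseChange}
\dd(L)\leq\dd(LK')\leq\dd(L)+\dd(K').
\end{equation}
A finite cover \textit{splits} over an analytic disc in $U$ if, over the completion of $\bar K$, it restricts to a disjoint union of copies of that disc. An infinite cover splits over a disc if all its finite subcovers do. We use resolution, contraction, adjunction, and intersection theory on arithmetic surfaces as in~\cite[Chapters 8--10]{Liu}.

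\section{Preliminaries}

In this section $k$ is algebraically closed, $\LL$ is a finite cover with group $G$, and $Y$ is the smooth projective curve with function field $\LL$. Let $S\subset X(K)$ be a finite set containing $B$.

\begin{definition}
Let $\XX$ be a regular projective model of $X$ over $\OO_K$ whose special fiber is reduced, with smooth components crossing normally, and on which the points of $S$ have distinct specializations. A point of the special fiber is \textit{special} if it is a node or one of these specializations. For a component $C$ containing $\nu(C)$ special points, put
$$\chi(C)=2g(C)-2+\nu(C).$$
We call $\XX$ a \textit{good model} of $(X,S)$ if $\chi(C)\geq0$ for every $C$.
\end{definition}

We have $\sum_C\chi(C)=2g-2+\#S$. If this number is positive, a good model exists after a finite extension of $K$, by stable reduction of pointed curves. Blowing up the specialization of a point of $S$ gives another good model. The new component has $\chi=0$, and the other values of $\chi$ are unchanged.

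For a component $C$, let $H$ be the henselization of $K(X)$ at $C$. It has uniformizer $\pi$ and imperfect residue field $k(C)$. For a finite extension $M/H$ with ramification index $e_{M/H}$, define the \textit{logarithmic different}
$$\delta(M/H)=v(\DD_{M/H})-1+\frac1{e_{M/H}}.$$
We write $\delta(C)=\delta(\LL H/H)$. Since $1$ has trace $[M:H]$, we have $v(\DD_{M/H})<v([M:H])+1$, so
\begin{equation}\label{eqTrivial}
\delta(C)<v(\#G)+1.
\end{equation}

A finite extension of discrete valuation rings is a local complete intersection. We use two standard consequences (see~\cite[Section 2]{Wae}). First, $v(\DD_{M/H})$ is the length of $\Omega_{\OO_M/\OO_H}$, where length is normalized so that $\OO_M/(y)$ has length $v(y)$. Second, if we write $\Omega_M=\Omega_{\OO_M/\OO_K}$, then $\OO_{M'}\otimes\Omega_M\to\Omega_{M'}$ is injective for every finite extension $M'/M$.

If differentiation on $\OO_M$ loses $a$ digits of precision, then the different has valuation at least $a$. The first proposition says that for a Galois extension it is nearly twice as large. The model case is $H(t^{1/p^n})$, whose Galois closure also contains $\mu_{p^n}$.

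\begin{proposition}\label{PropDouble}
Let $t\in\OO_H^\times$ be such that $dt$ is a basis of $\Omega_H$. Let $M/H$ be a finite Galois extension, and put
$$a=-\min_{y\in\OO_M}v(dy/dt).$$
Then $\delta(M/H)\geq 2a-c_1$, where $c_1$ depends only on $K$.
\end{proposition}
\begin{proof}
\textit{Step 1: the torsion of $\Omega_M$.} The module $\Omega_M$ is finitely generated of rank one. The residue field of $M$ is a function field in one variable over $k$, so the conormal sequence shows that $\Omega_M$ is generated by two elements. Hence $\Omega_M=\OO_M\omega\oplus T$ with $T$ a cyclic torsion module, of length $w$ say. By the definition of $a$ we have $dt\equiv\lambda\omega\bmod T$ with $v(\lambda)=a$. Since $\Omega_{\OO_M/\OO_H}=\Omega_M/\OO_M\,dt$,
$$v(\DD_{M/H})=a+w.$$
It remains to show that $w\geq a-c$.

\textit{Step 2: the torsion at infinite level.} Let $\bar\OO$ be the valuation ring of $\bar H$, and let $\bar\Omega=\Omega_{\bar\OO/\OO_K}$. This is the increasing union of the modules $\bar\OO\otimes\Omega_{M'}$. The description in Step 1 applies to every finite $M'/H$, so of any two torsion elements of $\bar\Omega$, one is a multiple of the other.

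Choose compatible primitive $p^n$th roots of unity $\zeta_n$, and put $\eta_n=d\zeta_n/\zeta_n$, so that $p\eta_{n+1}=\eta_n$. By Fontaine~\cite[Th\'eor\`eme 1]{Fontaine}, there is a constant $c_0$ such that in $\Omega_{\OO_{\bar K}/\OO_K}$, for integral $b$,
\begin{equation}\label{eqFontaine}
b\eta_n=0\quad\Longleftrightarrow\quad v(b)\geq ne-c_0.
\end{equation}
The same holds in $\bar\Omega$ for $b\in\bar\OO$. Indeed, for finite $K'/K$ we have $\OO_{HK'}=\OO_H\otimes\OO_{K'}$, so $\OO_H\otimes\Omega_{\OO_{K'}/\OO_K}$ is a direct summand of $\Omega_{HK'}$.

Fix an integer $q$ with $qe>c_0$. Then $p^n\eta_{n+q}\neq0$, so every element of $\bar\Omega$ killed by $p^n$ is a multiple of $\eta_{n+q}$.

\textit{Step 3: an invariant differential.} Put $n=\lfloor a/e\rfloor$ and $j=\lceil w/e\rceil$, so that $p^jT=0$. Let $\theta_0=\lambda p^{-n}t^{-1}\omega\in\Omega_M$. Then $p^n\theta_0\equiv dt/t\bmod T$. Because $M/H$ is Galois, every conjugate of $\theta_0$ lies in $\Omega_M$, and so differs from $\theta_0$ by an element of $T$. Therefore $\theta=p^j\theta_0$ is Galois invariant, and $p^n\theta=p^j\,dt/t$.

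Let $u$ be a $p^n$th root of $t$. By Step 2,
$$\theta-p^j\,\frac{du}{u}=b\,\eta_{n+q}\qquad\text{for some }b\in\bar\OO.$$
Let $H'=H(\zeta_{n+q})$, and for $\sigma\in\Gal(\bar H/H')$ write $\sigma u=\zeta_n^{i(\sigma)}u$ with $i(\sigma)\in\Z$. Applying $\sigma-1$ to the last equation and using \eqref{eqFontaine} gives
\begin{equation}\label{eqCocycle}
v\big(\sigma b-b+p^{j+q}\,i(\sigma)\big)\geq ne.
\end{equation}

\textit{Step 4: descent.} Ax's theorem~\cite{Ax} states that if all conjugates of $b$ over a henselian field of mixed characteristic satisfy $v(\sigma b-b)\geq A$, then that field contains some $b'$ with $v(b-b')\geq A-ep/(p-1)^2$. By \eqref{eqCocycle}, there is thus a $b'\in H'(u)$ with $v(b-b')\geq(n-2)e$.

The residue of $t$ is not a $p$th power in $k(C)$, which is the residue field of $H'$. So $H'(u)/H'$ is cyclic of degree $p^n$, and the valuation of an element is the minimum of the valuations of its coefficients in the basis $1,u,\ldots,u^{p^n-1}$. Choose $\sigma$ with $i(\sigma)=1$. The element $\sigma b'-b'+p^{j+q}$ has valuation at least $(n-2)e$, and its constant coefficient is $p^{j+q}$. Hence $j+q\geq n-2$, and
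$$w>(j-1)e\geq(n-q-3)e>a-(q+4)e.\qedhere$$
\end{proof}

The second proposition limits how quickly $\delta$ can decrease from a component to its neighbors. We make no extension of $K$ depending on the cover, since that would destroy the torsion found above.

\begin{proposition}\label{PropSubharmonic}
For every component $C$ of a good model $\XX$,
$$\sum_{C'\neq C}(C\cdot C')\,\big(\delta(C)-\delta(C')\big)\leq\chi(C).$$
\end{proposition}
\begin{proof}
Choose a regular projective model $\YY$ of $Y$ with a morphism $\phi\colon\YY\to\XX$, such that the reduced divisor $D_\YY$ formed by the special fiber and the closure of the preimage of $S$ has strict normal crossings. Take $\YY$ with as few vertical components as possible. Define $D_\XX$ in the same way. For a vertical component $E$ of $\YY$, let $\nu(E)$ be the number of points where it meets the rest of $D_\YY$, and put $\chi(E)=2g(E)-2+\nu(E)$. By adjunction, the relative canonical divisors satisfy
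$$(K_\XX+D_\XX)\cdot C=\chi(C),\qquad (K_\YY+D_\YY)\cdot E=\chi(E).$$

Pulling back differentials gives $K_\YY+D_\YY=\phi^*(K_\XX+D_\XX)+Q$, and $Q$ is vertical by the Riemann--Hurwitz formula on the generic fiber. If $E$ dominates $C'$ with ramification index $e_E$, its coefficient in $Q$ is $e_E\,\delta(C')$. Hence $\phi_*Q=\#G\sum_{C'}\delta(C')C'$. Write $\phi^*C=\sum\mu_EE$, with $\mu_E\geq0$. The projection formula gives
$$\sum_E\mu_E\,\chi(E)=\#G\,\Big(\chi(C)-\sum_{C'\neq C}(C\cdot C')\big(\delta(C)-\delta(C')\big)\Big).$$
We must show that the left side is nonnegative.

Call $E$ \textit{exceptional} if $\phi(E)$ is a point. A \textit{tail} is a maximal chain $E_1,\ldots,E_r$ of exceptional rational components with $\nu(E_1)=1$ and $\nu(E_i)=2$ for $i>1$. The special fiber is connected and is not entirely exceptional, so $E_r$ meets exactly one further vertical component $E_{r+1}$, which lies in no tail. By the minimality of $\YY$, we have $E_i^2\leq-2$ for $i\leq r$.

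Put $\mu_0=0$ and $\mu_i=\mu_{E_i}$. The equations $\phi^*C\cdot E_i=0$ give $\mu_{i-1}+\mu_{i+1}\geq2\mu_i$, and so $\mu_{r+1}\geq2\mu_1$. The tail therefore contributes $-\mu_1\geq-\mu_{r+1}/2$ to the sum. If $\tau(E)$ is the number of tails attached to $E$, it suffices to prove
\begin{equation}\label{eqTails}
\chi(E)\geq\tau(E)/2\qquad\text{for every $E$ that lies in no tail.}
\end{equation}

Suppose that $E$ is exceptional. Connectedness gives $\tau(E)\leq\nu(E)-1$, which settles the case $g(E)\geq1$. If $g(E)=0$, then $\nu(E)\geq2$ because $E$ lies in no tail, and for the same reason $\nu(E)\geq3$ if $\tau(E)>0$. In either case \eqref{eqTails} follows.

Suppose that $E$ dominates a component $C'$. If $g(C')\geq1$, then $g(E)\geq1$ and we are done. Otherwise $C'$ has at least two special points. It is enough to find, above each special point $x$, a point where $E$ meets a component of $D_\YY$ lying in no tail, since then $\nu(E)\geq\tau(E)+2$.

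Let $\XX'$ be the normalization of $\XX$ in $\LL$, and let $x'$ be a point above $x$ on the image of $E$. By going down, $x'$ also lies on a curve above the other component of $D_\XX$ through $x$. Let $E'$ be the strict transform of that curve. The fiber of $\YY\to\XX'$ over $x'$ is connected and meets both $E$ and $E'$. If it is a point, then $E$ meets $E'$ there. Otherwise $E$ meets a component of this fiber. If that component lay in a tail, the whole fiber would be contained in that tail, and so could not meet $E'$.
\end{proof}

We now follow $\delta$ toward a point $x\in S$. Let $C_0$ be the component to which $x$ specializes, and let $z$ be a local equation for the closure of $x$ in $\XX$. Blow up the specialization of $x$ repeatedly, obtaining components $C_1,C_2,\ldots$. The valuation of $C_j$ is the Gauss valuation of the disc $D_j=\{v(z)\geq j\}$ about $x$. Put $\delta_j(x)=\delta(C_j)$.

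\begin{lemma}\label{LemmaChain}
There is a constant $c_2\geq 0$, depending only on $K$, such that the following hold.
\begin{enumerate}[(a)]
\item The sequence $(\delta_j(x))_{j\geq0}$ is convex and non-increasing.
\item If $x\notin B$, there is an integer $J\geq1$ with $2J\leq\delta_0(x)+c_2$ such that $\LL$ splits over $D_J$ and $\dd(\LL_x)-1\leq\delta_J(x)\leq\dd(\LL_x)$.
\item If $x\in B$ and $\LL$ has ramification index $r$ at $x$, then $2v(r)\leq\delta_0(x)+c_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $j\geq1$, Proposition~\ref{PropSubharmonic} applied to $C_j$ after $j+1$ blow-ups gives $2\delta_j\leq\delta_{j-1}+\delta_{j+1}$. The sequence is bounded above by \eqref{eqTrivial}, and a convex sequence that is bounded above is non-increasing.

(b) This is Dwork's transfer argument. Choose an affine neighborhood $\operatorname{Spec}A\subset\XX$ of the specialization of $x$ on which $z$ is an \'etale coordinate, and which misses the other components and the closure of $B$. Let $A'$ be the integral closure of $A$ in $\LL$, and let $\partial=d/dz$. Since $A'[1/p]$ is \'etale over $A[1/p]$, it is stable under $\partial$. Let $a$ be as in Proposition~\ref{PropDouble}, for the component $C_0$ and $t=1+z$. The ring $A'$ is normal, and its height one primes containing $p$ are the conjugate primes above $C_0$. Hence $\pi^{\lceil a\rceil}\partial A'\subset A'$.

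Let $P\in Y(\bar K)$ lie above $x$. Elements of $A'$ take integral values at $P$. So for $y\in A'$, the $n$th coefficient of the Taylor series
$$\sum_{n\geq0}\frac{(\partial^ny)(P)}{n!}\,z^n$$
has valuation at least $-n(\lceil a\rceil+e)$. These series converge on $D_J$ for $J=\lceil a\rceil+e+1$. They define a section of $Y$ over $D_J$ through $P$, defined over $K(P)=\LL_x$.

Thus $Y$ restricts over $D_J$ to the product of $D_J$ with the fiber over $x$. After completion, the extension at $C_J$ is then the constant extension by $\LL_x$, which has the same different as $\LL_x/K$. This gives the bounds on $\delta_J(x)$. The bound on $J$ is Proposition~\ref{PropDouble}.

(c) Let $y\in\LL$ be a uniformizer at a point above $x$. Over a finite extension of $K$, a small disc about that point has coordinate $z^{1/r}$, and $y=b_1z^{1/r}+b_2z^{2/r}+\cdots$ with $b_1\neq0$. For large $j$, the Gauss valuation with $v(z)=j$ on this disc is a valuation of $\LL$ above $C_j$ for which the first term dominates. So $v(z\,dy/dz)=v(y)-v(r)$. Multiply $y$ by a power of $\pi$ so that $0\leq v(y)<1$. For the component $C_j$ and $t=z/\pi^j$ we then have $a\geq v(r)-1$. Now apply Proposition~\ref{PropDouble} and (a).
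\end{proof}

\section{Main Results}

Suppose that the fiber over $x$ has small different, but that the cover splits only over a very small disc about $x$. By Lemma~\ref{LemmaChain}, the sequence $\delta_j(x)$ must then fall by about $2J$ in $J$ steps, so its initial slope is about $2$ or more. Marking the point $x$ adds only $1$ to the total slope allowed by Proposition~\ref{PropSubharmonic}. There is therefore room for at most $2g-2+s$ such points. We first prove the uniform version of this statement.

\begin{theorem}\label{TheoremInequality}
Let $x_1,\ldots,x_m$ be distinct points of $U(\bar K)$, where $m=2g-1+s$. Let $x_0\in U(\bar K)$ be any point, and let $z$ be a local parameter at $x_0$. There is a constant $c$ with the following property. For every finite cover $\LL$ of $U$, if $\dd=\max_{1\leq i\leq m}\dd(\LL_{x_i})$, then:
\begin{enumerate}[(a)]
\item $\dd(\LL_{x_0})\leq2m\dd+c$;
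\item $\LL$ splits over the disc $v(z)\geq m\dd+c$ about $x_0$;
\item every ramification index $r$ of $\LL$ over $B$ satisfies $v(r)\leq m\dd+c$.
\end{enumerate}
\end{theorem}
\begin{proof}
Passing to the completion of the maximal unramified extension of $K$ changes none of the quantities involved. By \eqref{eqBaseChange}, a fixed finite extension of $K$ changes only $c$. So does a change of the local parameter. We may therefore assume that $k$ is algebraically closed, that $B$ and all the $x_i$ are rational, and that $(X,S)$ has a good model $\XX$, where $S=B\cup\{x_1,\ldots,x_m\}$.

Blow up the specialization of each of $x_1,\ldots,x_m$ once, and add the inequalities of Proposition~\ref{PropSubharmonic} over the components coming from $\XX$. The terms involving two such components cancel, leaving
$$\sum_{i=1}^m\big(\delta_0(x_i)-\delta_1(x_i)\big)\leq2g-2+s+m=2m-1.$$
Choose $i$ with $\delta_0(x_i)-\delta_1(x_i)\leq2-1/m$, and let $J$ be given by Lemma~\ref{LemmaChain}(b) for $x_i$. By convexity,
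$$2J-c_2\leq\delta_0(x_i)\leq\delta_J(x_i)+\Big(2-\frac1m\Big)J\leq\dd+\Big(2-\frac1m\Big)J.$$
It follows that $J\leq m(\dd+c_2)$, and then that $\delta_0(x_i)\leq2m(\dd+c_2)$.

If $x_0\notin S$, blow up its specialization until it is separated from those of $S$. This gives a good model $\XX_1$ of $(X,S\cup\{x_0\})$, independent of $\LL$. Suppose $C$ and $C'$ are adjacent components of $\XX_1$ with $\delta(C)>\delta(C')$. Add the inequalities of Proposition~\ref{PropSubharmonic} over all components on which $\delta\geq\delta(C)$. Every term that does not cancel is positive, so
$$\delta(C)-\delta(C')\leq2g-2+\#S+1=2m.$$
The special fiber is connected, so $\delta\leq2m\dd+c_3$ on every component of $\XX_1$. The three claims now follow from Lemma~\ref{LemmaChain}, applied on $\XX_1$ to $x_0$ and to the points of $B$.
\end{proof}

\TheoremMain
\begin{proof}
If (i) fails, there are $m$ distinct points $x_i$ with $\dd(\LL_{x_i})<\infty$. The quantity $\dd$ in Theorem~\ref{TheoremInequality} is then bounded over all finite subcovers of $\LL$. Parts (a) and (b), applied to an arbitrary point $x_0$, give (ii).
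\end{proof}

\begin{remark}
A tame fiber does not force splitting for purely local reasons. For $q=p^n$, the equation $y^q-qy=z$ defines an \'etale cover of the open unit disc. Its fiber over $0$ is generated by the $(q-1)$th roots of $q$, so it is tame. But the branch $y=-z/q+\cdots$ takes integral values, so it cannot converge beyond $v(z)=v(q)$. The compositum of these covers has a tame fiber over $0$ and splits over no disc about $0$.
\end{remark}

\section{Applications and Examples}

From now on $F$ is a number field. Given an embedding of $\bar F$ into $\bar F_\pp$ and a subfield $L\subset\bar F$ containing $F$, we write $\dd(L)$ for $\dd(LF_\pp)$.

\subsection{Recursive towers.}

Let $X$ be defined over $F$, and let $R\subset X\times X$ be a reduced curve over $F$, each of whose components dominates both factors. If $(x,x')\in R$, we call $x'$ a \textit{successor} of $x$. The points reached from $x$ in $n$ such steps are its \textit{descendants of generation $n$}. Let $F_n(x)$ be the field generated over $F$ by $x$ and its descendants of generation at most $n$, and let $F_\infty(x)=\bigcup F_n(x)$. These definitions apply to the generic point $\eta$ of $X$, regarded as a point over an algebraic closure of $F(X)$. The fields $\LL_n=F_n(\eta)$ are Galois over $F(X)$.

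\begin{definition}\label{DefRecursion}
The recursion $R$ is \textit{finitely branched} if $\LL_\infty$ is unramified outside a finite set $B\subset X(\bar F)$, and $\bar F\LL_\infty$ is infinite over $\bar F(X)$.
\end{definition}

We need a prime at which alternative (ii) of Theorem~\ref{TheoremMain} fails. It will come either from a point of $B$ with unbounded ramification or from a periodic point. The next two lemmas prepare the second case.

Let $f,h_1,\ldots,h_r\colon V\to W$ be nonconstant maps of connected smooth projective curves over $\bar\Q$, with $f$ \'etale. A \textit{chain} of length $n$ consists of indices $i_1,\ldots,i_n$ and points $y_1,\ldots,y_n$ of $V$ with $h_{i_j}(y_j)=f(y_{j+1})$ for $j<n$. It starts at $f(y_1)$ and ends at $h_{i_n}(y_n)$. By means of the starting point, the chains of length $n$ form a finite \'etale cover $V_n\to W$. A chain is \textit{closed} if it ends where it starts. Its \textit{multiplier} is then the derivative of the end point with respect to the starting point.

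\begin{lemma}\label{LemmaMultiplier}
If the Galois closures of the covers $V_n$ generate an infinite extension of $\bar\Q(W)$, then some closed chain has a multiplier that is not an algebraic integer.
\end{lemma}
\begin{proof}
The hypothesis implies $g(W)\geq1$. A closed chain over $\mathbb C$ with multiplier different from $1$ is isolated, hence defined over $\bar\Q$, so we may work over $\mathbb C$.

Let $\tilde W$ be the universal cover, and write $W=\Gamma\backslash\tilde W$ and $V=\Gamma'\backslash\tilde W$, so that $f$ is the natural map. Lift each $h_i$ to a holomorphic self-map $\tilde h_i$ of $\tilde W$, and let $\Sigma$ be the semigroup generated by $\Gamma$ and the $\tilde h_i$. The entries of the chains starting at the image of $z\in\tilde W$ are the images of points $\sigma(z)$ with $\sigma\in\Sigma$. Consequently:
\begin{equation}\label{eqNoSubgroup}
\text{no finite index subgroup $\Gamma''\subset\Gamma$ satisfies $\sigma\Gamma''\subset\Gamma'\sigma$ for all $\sigma\in\Sigma$.}
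\end{equation}
Otherwise $\Gamma''\backslash\tilde W$ would dominate every component of every $V_n$.

\textit{Case 1: $g(W)=1$.} Here $\tilde h_i(z)=a_iz+b_i$, with $a_i$ in the field $\operatorname{End}(W)\otimes\Q$. Let $\OO$ be its ring of integers. If every $a_i$ lay in $\OO$, then $\Gamma''=N\Gamma$ would contradict \eqref{eqNoSubgroup} for any $N\geq1$ with $N\OO\Gamma\subset\Gamma'$. So some $a_i$ is not integral. The fixed point of $\tilde h_i$ gives a closed chain with multiplier $a_i$.

\textit{Case 2: $g(W)\geq2$, and some $h=h_i$ is ramified.} We use only chains built from $h$. Put $a=\deg f$ and $b=\deg h$. The Riemann--Hurwitz formula gives $a>b$. By the Schwarz--Pick lemma, every multiplier has absolute value less than $1$ in every complex embedding. It therefore suffices to find a nonzero multiplier.

No multiplier equals $1$, so the Lefschetz formula counts the closed chains of length $n$ without multiplicity. The operator $f_*h^*$ has $L^2$ norm at most $\sqrt{ab}$ on harmonic $1$-forms, so there are $a^n+b^n+O((ab)^{n/2})$ of them. A closed chain with multiplier zero contains a critical point of $h$. Reading the chain backward from that point, there are at most $b$ choices at each step, so there are $O(nb^n)$ such chains. For large $n$, some multiplier is nonzero.

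\textit{Case 3: $g(W)\geq2$, and every $h_i$ is \'etale.} Now $\Sigma\subset\mathrm{PSL}_2(\R)$, and every multiplier has absolute value $1$ in every complex embedding. By Kronecker's theorem it suffices to find a multiplier that is not a root of unity. The fixed point of an elliptic element of infinite order in $\Sigma$ will provide one.

We claim that the identity is not isolated in $\Sigma$. For $\sigma\in\Sigma$, write $\sigma^n=\gamma_nu_n$ with $\gamma_n\in\Gamma$ and $u_n$ in a fixed compact set. For suitable $n<n'$, the element
$$u_{n'}u_n^{-1}=\gamma_{n'}^{-1}\sigma^{n'-n}\gamma_n\in\Sigma$$
is arbitrarily close to the identity. If the identity were isolated, every $\sigma$ would have a positive power in $\Gamma$, and $\Sigma$ would be a discrete group. It would contain $\Gamma'$ with finite index, and the normal core of $\Gamma'$ would contradict \eqref{eqNoSubgroup}. This proves the claim.

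So $\Sigma$ contains elements $\sigma_l=\exp(\epsilon_lA_l)$ with $\epsilon_l\to0^+$ and $A_l\to A\neq0$ in $\mathfrak{sl}_2(\R)$. Consider the closed convex cone generated by the $\Gamma$-conjugates of $A$. Fix a hyperbolic $\gamma\in\Gamma$. Since $\Gamma$ acts irreducibly on $\mathfrak{sl}_2(\R)$, some conjugate of $A$ has a nonzero component on the expanding eigenline of $\operatorname{Ad}\gamma$. Applying powers of $\gamma$ shows that the cone contains a nonzero nilpotent element. The sum of this element and a non-proportional $\Gamma$-conjugate is elliptic.

Ellipticity is an open condition, so some finite sum $A'=\sum_j n_j\operatorname{Ad}(\gamma_j)A$, with $\gamma_j\in\Gamma$ and positive integers $n_j$, is elliptic. For large $l$, the elements
$$\prod_j\gamma_j\sigma_l^{n_j}\gamma_j^{-1}=\exp\big(\epsilon_l(A'+o(1))\big)\in\Sigma$$
are rotations through nonzero angles tending to $0$. They lie in a finitely generated linear group, whose torsion elements have bounded order by Selberg's lemma. So they eventually have infinite order.
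\end{proof}

\begin{lemma}\label{LemmaSchwarz}
Let $W$ be a smooth projective curve of positive genus over a $p$-adic field $K$, and let $z$ be a local parameter at $w\in W(K)$. There is a constant $c$ such that, for every large integer $j$, every analytic map $\psi$ from the disc $v(z)\geq j$ about $w$ to $W$ with $\psi(w)=w$ satisfies $v(\psi'(w))\geq-j-c$.
\end{lemma}
\begin{proof}
Choose a proper model $\mathcal W$ of $W$ and a regular differential $\omega$ not vanishing at $w$, scaled so that it extends to a section of $\Omega_{\mathcal W/\OO_K}$. Let $\OO$ be the ring of the Gauss valuation on the field of meromorphic functions on the disc. By properness, $\psi$ defines an $\OO$-point of $\mathcal W$. The derivation $\pi^j\,d/dz$ preserves $\OO$, so the analytic function $\pi^j\psi^*\omega/dz$ lies in $\OO$. Its value at $w$ is therefore integral. That value is $\pi^j\psi'(w)\,(\omega/dz)(w)$.
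\end{proof}

\begin{proposition}\label{PropGrowth}
Let $R$ be finitely branched. There are a prime $\pp$, an embedding $\bar F\subset\bar F_\pp$, an integer $N$, and $\kappa>0$ such that any distinct points $x_1,\ldots,x_N\in U(\bar F)$ satisfy
$$\max_i\dd\big((\LL_n)_{x_i}\big)\geq\kappa n-O(1).$$
\end{proposition}
\begin{proof}
Regard each point $y$ of the normalization of $R_{\bar F}$ as an edge from its first projection to its second. Let $e_1(y)$ and $e_2(y)$ be the ramification indices of the two projections at $y$. Give the edge the weight $\rho(y)=e_2(y)/e_1(y)$, and give a path the product of the weights of its edges.

Fix $b\in X(\bar F)$, and extend $\operatorname{ord}_b$ to the algebraic closure of $F(X)$. A sequence of successors $\eta=\eta_0,\ldots,\eta_i$ specializes to a path $y_1,\ldots,y_i$ starting at $b$, and every such path arises in this way. The value groups of $\bar F(\eta_i)$ and $\bar F(\eta_{i-1},\eta_i)$ are generated, respectively, by
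\begin{equation}\label{eqWeights}
\rho(y_1)\cdots\rho(y_i)\qquad\text{and}\qquad\rho(y_1)\cdots\rho(y_{i-1})/e_1(y_i).
\end{equation}

\textit{Case 1: some closed path has a weight that is not an integer.} Suppose it is based at $b$ and has length $\ell$, and let $p$ divide the denominator of its weight. By \eqref{eqWeights}, $p^l$ divides the ramification index of $\LL_{l\ell}$ at $b$ for every $l$. Theorem~\ref{TheoremInequality}(c) gives the result, with $N=m$, for every $\pp$ above $p$.

\textit{Case 2: all closed paths have integer weight.} We first show that the ramification indices of the $\LL_n$ are bounded. If $\eta_i$ specializes outside $B$, then $F_\infty(\eta_i)/F(\eta_i)$ is unramified at our valuation. So, by Abhyankar's lemma, the value group of $\LL_\infty$ at $b\in B$ is generated by the second numbers in \eqref{eqWeights}, taken over paths all of whose edges start in $B$. Deleting closed subpaths from $y_1,\ldots,y_{i-1}$ shows that each of these is an integer multiple of one of finitely many rational numbers. The value group is therefore discrete.

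Choose $n_0$ so that $\LL_\infty/\LL_{n_0}$ is everywhere unramified. Let $W$ and $V$ be the curves with function fields $\bar F\LL_{n_0}$ and $\bar F\LL_{n_0+1}$, and let $f\colon V\to W$ be the natural \'etale map. Consider the finitely many $\bar F$-embeddings of $\bar F\LL_{n_0}$ into the algebraic closure of $F(X)$ that send $\eta$ to a successor $\eta'$. Each has image $\bar FF_{n_0}(\eta')\subset\bar F\LL_{n_0+1}$, and so defines a map $h_i\colon V\to W$.

The entries of the chains of length $n$ starting at the generic point of $W$ generate the fields $\bar FF_{n_0+1}(\eta')$, where $\eta'$ runs over the descendants of $\eta$ of generation less than $n$. Together they generate $\bar F\LL_{n_0+n}$. By Lemma~\ref{LemmaMultiplier}, there is a closed chain, of length $\ell$ and based at $w$ say, whose multiplier $\lambda$ has $v(\lambda)<0$ for some embedding $\bar F\subset\bar F_\pp$.

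Let $K$ be a finite extension of $F_\pp$ that contains the constants of $\LL_{n_0}$ and over which $w$ is defined. Put $N=2g(W)-1$, and choose a point of $W$ above each $x_i$. Apply Theorem~\ref{TheoremInequality}(b) to these points and to the cover $K\LL_n$ of the unpunctured curve $W$, where $n=n_0+l\ell$. Writing $\dd_n$ for the maximum in the statement, we find that the cover splits over a disc $v(z)\geq N\dd_n+O(1)$ about $w$.

Going $l$ times around the closed chain gives a point of $V_{l\ell}$ above $w$, which extends to a section over this disc. Taking end points gives an analytic map from the disc to $W$ that fixes $w$ and has derivative $\lambda^l$ there. By Lemma~\ref{LemmaSchwarz}, $N\dd_n\geq l\,|v(\lambda)|-O(1)$.
\end{proof}

The field $(\LL_n)_x$ can be larger than $F_n(x)$, since distinct descendants of $\eta$ may collide at $x$. A single finite extension accounts for the difference.

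\begin{lemma}\label{LemmaCompare}
Let $R$ be finitely branched. There is a finite extension $F'/F$ such that $(\LL_n)_x\subset F'F_n(x)$ for all $x\in U(\bar F)$ and all large $n$.
\end{lemma}
\begin{proof}
Let $B_\infty\subset B$ be the set of points at which the ramification indices of the $\LL_n$ are unbounded. Choose $n_0$ so that $\LL_\infty/\LL_{n_0}$ is unramified away from $B_\infty$. The curve with function field $\LL_{n_0+1}$ maps birationally onto its image in a power of $X$, by means of $\eta$ and its descendants. So at all but finitely many of its closed points, the residue field is generated by the specializations of these descendants. Let $F'$ be a finite Galois extension of $F$ containing the remaining residue fields.

Fix a place of $\LL_\infty$ above $x\in U(\bar F)$. It is discrete. For each descendant $\eta'$ of $\eta$, it is then discrete on $F_\infty(\eta')\subset\LL_\infty$, so $\eta'$ does not specialize into $B_\infty$. Hence $F_{n_0+1}(\eta')/F_{n_0}(\eta')$ is unramified at our place.

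Now $\LL_{n_0+j+1}$ is obtained from $\LL_{n_0+j}$ by adjoining the fields $F_{n_0+1}(\eta')$ with $\eta'$ of generation $j$, and $\LL_{n_0+j}$ already contains each $F_{n_0}(\eta')$. Taking residue fields commutes with such unramified composita. By induction, $(\LL_{n_0+j+1})_x$ is generated by the residue fields of the $F_{n_0+1}(\eta')$ with $\eta'$ of generation at most $j$. Each of these lies in $F'F_{n_0+j+1}(x)$.
\end{proof}

\TheoremRecursive
\begin{proof}
Take $\pp$, $N$, and $\kappa$ from Proposition~\ref{PropGrowth}. Choose distinct descendants $x_1,\ldots,x_N$ of $\alpha$ outside $B$, of generation at most $n_1$. By Lemma~\ref{LemmaCompare}, each $(\LL_n)_{x_i}$ lies in $F'F_{n+n_1}(\alpha)$ for large $n$. Proposition~\ref{PropGrowth} and \eqref{eqBaseChange} give $\dd(F_n(\alpha))\geq\kappa n-O(1)$. Since $F_n(\alpha)/F$ is Galois, this bound holds at every prime above $\pp$, which gives the statement about root discriminants.
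\end{proof}

\subsection{Preimage fields of rational maps.}

\begin{corollary}\label{CorArboreal}
Let $\varphi\in F(z)$ have degree at least $2$, and let $\alpha\in\PP^1(F)$ have infinite backward orbit. Then $F\big(\bigcup_n\varphi^{-n}(\alpha)\big)$ is ramified at infinitely many primes or is deeply ramified at some prime. The latter holds whenever $\varphi$ is post-critically finite, at a prime independent of $\alpha$. For a post-critically finite polynomial, it holds at every prime dividing the degree.
\end{corollary}
\begin{proof}
If $\varphi$ is not post-critically finite, then infinitely many primes ramify, by Theorem~5 of~\cite{BIJJLMRS}. Otherwise $R=\{(\varphi(y),y)\}$ is finitely branched, and Theorem~\ref{TheoremRecursive} applies. For a polynomial, the loop at $\infty$ has weight $1/\deg\varphi$, so Case 1 of Proposition~\ref{PropGrowth} applies at every prime dividing the degree.
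\end{proof}

The last statement confirms, for post-critically finite polynomials, the expectation in the introduction of~\cite{AHM}, with no assumption on the reduction.

\subsection{Towers of genus zero.}

Without a recursion there are no periodic points. We find the prime instead from the product formula and the classical area theorem for univalent functions.

\TheoremGenusZero
\begin{proof}
Let $\LL$ be the compositum of the Galois closures of the covers $\varphi_n$. For $\alpha\notin B$, the field in the statement is $\LL_\alpha$. Suppose that no prime has the stated property. Then alternative (ii) of Theorem~\ref{TheoremMain} holds at every prime.

Change coordinates so that $0\notin B$. For every place $\nu$ of $F$ there is then an $r_\nu>0$ such that all inverse branches of all the $\varphi_n$ are meromorphic on $|z|_\nu<r_\nu$. At archimedean places this holds because discs are simply connected. We may take $r_\nu=1$ at almost all $\nu$, since an \'etale Galois cover of a $p$-adic disc of degree prime to $p$ splits~\cite[Section 6.3]{Berkovich}.

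Let $\psi_1,\ldots,\psi_D$ be the inverse branches at $0$ of one map $\varphi_n$ of degree $D\geq2$. On each of our discs they are injective and have disjoint images. The nonzero algebraic numbers
$$c_{ij}=\frac{\psi_i'(0)\,\psi_j'(0)}{(\psi_i(0)-\psi_j(0))^2}\qquad(i\neq j)$$
are unchanged if all branches are composed with one M\"obius transformation. This also defines them when a branch has a pole at $0$. Their product $\Pi$ is Galois invariant, so it lies in $F^\times$.

Fix $i$ and a place $\nu$, and put $r=r_\nu$. Normalize so that $\psi_i(z)=1/z+O(z)$. Then $c_{ij}=-\psi_j'(0)$.

Suppose $\nu$ is finite. If $|u|_\nu>1/r$, the analytic function $z\psi_i(z)-uz=1-uz+\cdots$ has a zero in the disc, so $\psi_i$ takes the value $u$. The other branches are therefore bounded by $1/r$, and $|c_{ij}|_\nu\leq r^{-2}$.

Suppose $\nu$ is archimedean. By the area theorem, the complement of the image of $\psi_i$ has area at most that of a disc of radius $1/r$. The image of $\psi_j$ has area at least that of a disc of radius $r|\psi_j'(0)|_\nu$. Hence $\sum_{j\neq i}|c_{ij}|_\nu^2\leq r^{-4}$, and the geometric mean of these $|c_{ij}|_\nu$ is at most $r^{-2}(D-1)^{-1/2}$.

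Let $n_\nu=[F_\nu:\Q_\nu]/[F:\Q]$. The product formula for $\Pi$ now gives
$$1\leq(D-1)^{-1/2}\prod_\nu r_\nu^{-2n_\nu}.$$
This bounds $D$ independently of $n$, a contradiction.
\end{proof}

\subsection{Examples and remaining questions.}

The recursion $y^2=(x^2+1)/2x$ defines an optimal tame tower over $\mathbb F_{p^2}$ for every odd $p$~\cite{GS}. Over $\Q$ it is finitely branched, with $B=\{0,\infty,\pm1,\pm i\}$, and the loop at $\infty$ has weight $1/2$. So every rational starting point with infinitely many descendants gives a field that is deeply ramified at $2$.

Finitely branched recursions are plentiful. Let $h\in F(z)$ be any nonconstant function, and put $B=h^{-1}\{0,1,\infty\}$. Belyi's theorem gives $f\in\Q(z)$ such that $f(B)$ and the critical values of $f$ lie in $\{0,1,\infty\}$. Replacing $f$ by a power, we may assume $\deg f>\deg h$. The recursion $f(y)=h(x)$ is unramified outside $B$, and points outside $B$ have successors outside $B$. The tower is geometrically infinite, since a descendant of $\eta$ of generation $n$ has degree at least $(\deg f/\deg h)^n$ over $\bar F(\eta)$. Theorem~\ref{TheoremRecursive} applies to all of these recursions.

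Three questions are left open. We do not know whether the exceptional points allowed in Theorem~\ref{TheoremMain}(i) ever occur. We treat only curves, whereas Conjecture~6 of~\cite{BIJJLMRS} is stated in all dimensions. Finally, Theorem~\ref{TheoremRecursive} concerns the field generated by all descendants. It rules out tameness for any single branch having that field as its Galois closure, but it does not estimate the root discriminants along the branch.

\end{document}
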